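\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newtheorem{obse}[theo]{Observation}
\newtheorem{ques}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{example}[theo]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Trop}{\operatorname{Trop}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
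\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exponential-algebraic closedness of varieties in general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Zilber's exponential-algebraic closedness conjecture, which implies that the complex exponential field is quasiminimal. Let $V\subseteq\C^n\times(\C^*)^n$ be an additively free variety of dimension $n$ whose additive projection has dimension $d$. We show that, up to an error $o(R^d)$, $V$ has at least as many exponential points of size $R$ as its translates by the compact torus have on average. Then we relate this average to the geometry of $V$ at infinity and prove the conjecture, with Zariski density and with no bound on $n$, in three situations: when the projection is in general position with respect to the fibres, when the fibres are curves not contained in cosets, and when the fibres are nondegenerate complete intersections with full-dimensional Newton polytopes.
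\end{abstract}

\pagestyle{plain}
\maketitle

\section{Introduction}

An uncountable structure is quasiminimal if its definable subsets are countable or cocountable. In the presence of a homogeneous pregeometry such a structure generates an uncountably categorical class \cite{BHHKK}, and much of geometric stability theory becomes available. A recent instance is the work of Berenstein and Vassiliev \cite{BV} on $H$-structures and beautiful pairs. The example behind that work, and behind most of the subject, is complex exponentiation. Zilber \cite{Zi} built a quasiminimal exponential field and conjectured that it is isomorphic to $\C_{\exp}$, but it is not known whether $\C_{\exp}$ is quasiminimal.

Bays and Kirby \cite[Theorem 1.5]{BK} showed that quasiminimality follows from the \emph{exponential-algebraic closedness conjecture}. This says that every free and rotund variety $V\subseteq\C^n\times(\C^*)^n$ meets the graph $\Gamma$ of the exponential map. See \cite{AG} for the definitions and a survey, and \cite{Ba} for the relation with Zilber's stronger axiom. Let $Z$ be the Zariski closure of the projection of $V$ to $\C^n$ and let $d=\dim Z$. Brownawell and Masser \cite{BM} proved the conjecture for $d=n$, and a geometric proof was given by Aslanyan, Kirby and Mantova \cite{AKM}. Mantova and Masser \cite{MM} settled the case $d=1$. Gallinaro \cite{Ga} used tropical geometry to treat products $Z\times W$ with $Z$ linear, which led to the quasiminimality of complex powers \cite{GK}. These results leave open the nonlinear $Z$ of intermediate dimension.

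The problem becomes easier if $V$ is allowed to move. Kirby \cite{Ki} proved the conjecture for exponentiation blurred by a dense subgroup. For exponential sums, Kazarnovskii \cite{Ka1,Ka2} expressed the average number of solutions as a Monge--Amp\`ere mass. An average says nothing about a given system, whose solutions may all escape to infinity for arithmetic reasons (see Example \ref{resonance}).

In this paper we first show that this escape never affects the leading term. We only assume that $V$ is \emph{additively free}, that is, that no nonzero integer combination of $z_1,\dots,z_n$ is constant on $Z$. For $c$ in the compact torus $\mathbb{S}^n$, let $\Gamma_c$ be defined by $e^{z_j}=c_jw_j$ for $j\le n$, and let $dc$ be the Haar probability measure. In section \ref{sec:average} we prove:\\

\noindent\textbf{Theorem \ref{density}} Let $V\subseteq\C^n\times(\C^*)^n$ be irreducible, additively free and of dimension $n$, let $V'\subsetneq V$ be Zariski closed and let $\varphi\geq0$ be continuous with compact support in $\C^n$. Then, as $R\to\infty$,
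$$\sum_{(z,w)\in(V\setminus V')\cap\Gamma}\varphi(z/R)\ \geq\ \int_{\mathbb{S}^n}\sum_{(z,w)\in V\cap\Gamma_c}\varphi(z/R)\,dc\ -\ o(R^d).$$

We then give algebraic conditions under which the average has order $R^d$. They involve the asymptotic cone $Z_\infty$ of $Z$ and the generic fibre $W$ of $V\to Z$. In section \ref{sec:geometry} we prove:\\

\noindent\textbf{Theorem \ref{main}} Let $V\subseteq\C^n\times(\C^*)^n$ be irreducible, additively free and of dimension $n$. Assume one of the following.
\begin{enumerate}
\item[(i)] $Z_\infty$ meets the complex span of each cone of $\Trop(W)$ only at the origin.
\item[(ii)] $d=n-1$ and no nontrivial monomial in $w_1,\dots,w_n$ is algebraic over $\C(Z)$ on $V$.
\item[(iii)] The ideal of $W$ is generated by a nondegenerate system of $d$ Laurent polynomials whose Newton polytopes have dimension $n$.
\end{enumerate}
Then $V\cap\Gamma$ is Zariski dense in $V$. Moreover, there is $\kappa>0$ such that for every Zariski closed $V'\subsetneq V$ and all large $R$, the set $(V\setminus V')\cap\Gamma$ has at least $\kappa R^d$ points with $|z|\le R$.\\

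Condition (i) puts no restriction on $W$. It holds for every $V$ after a general linear change of the additive coordinates, and for $d=n$ it is empty, so it contains the theorem of \cite{BM}. Conditions (ii) and (iii) put no restriction on the shape of $Z$. For instance, (iii) solves systems of any number of equations $a_{i0}+\sum_ja_{ij}e^{p_j(x)}=0$ with polynomial exponents of arbitrary degrees (Example \ref{borel}). We do not prove the whole conjecture, nor the quasiminimality of $\C_{\exp}$. Our theorems say nothing when the average is $o(R^d)$, and Theorem \ref{main} does not cover all the varieties treated in \cite{Ga,MM}.

The proof uses no equidistribution theorem and no Diophantine hypothesis. We impose the equations one at a time. Solutions can only be lost where $\Gamma$ is exponentially close to a variety that it does not meet transversally. We construct a polynomial of degree $D$ that vanishes there to an order $N$ much larger than $D$, and an energy estimate bounds the loss by a multiple of $D/N$. Playing multiplicity against degree in this way is a classical idea of transcendence theory, and its closest use that we know is in the second main theorem of Noguchi, Winkelmann and Yamanoi \cite{NWY}. We take limits of measures in a space of valuations, in the spirit of \cite{BJ}, and we rely on the pluripotential theory of Bedford and Taylor \cite{BT}.

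This paper is organized as follows. In section \ref{sec:prelim} we fix notation and recall the facts we need. In section \ref{sec:transversal} we introduce the limit space and its transversal points, and we construct the auxiliary polynomials. Section \ref{sec:energy} shows that the other points carry no energy. In section \ref{sec:average} we prove Theorem \ref{density}. Finally, in section \ref{sec:geometry} we prove Theorem \ref{main}, give examples and leave some questions.

\section{Preliminaries: varieties at infinity}\label{sec:prelim}

In this section we review asymptotic cones, tropical varieties and Monge--Amp\`ere measures. We use \cite{Ch}, \cite[Chapter 3]{MS} and \cite[Chapter III]{De} as background.

The \emph{asymptotic cone} $Z_\infty$ of $Z\subseteq\C^n$ is the zero set of the leading forms of the polynomials that vanish on $Z$.

\begin{fact}\label{cone}
Let $Z$ be irreducible of dimension $d$. As $R\to\infty$, the sets $R^{-1}Z$ converge to $Z_\infty$, and their currents of integration converge to a positive cycle of dimension $d$ with support $Z_\infty$.
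\end{fact}

For a nonzero Laurent polynomial $P=\sum a_\chi t^\chi$ over a field $L$ and a real vector $\tau$, let $h_P(\tau)$ be the maximum of $\langle\chi,\tau\rangle$ over the monomials of $P$, and let $\ini_\tau P$ be the sum of the terms where it is attained. For an ideal $I$, let $\ini_\tau I$ be generated by the $\ini_\tau P$ with $P\in I$. We give the unit ideal infinite height. If $W$ is the variety of $I$, then $\Trop(W)$ is the set of $\tau$ for which $\ini_\tau I$ is a proper ideal. By a \emph{seminorm} on a ring we mean a map $u$ to $[-\infty,\infty)$ with $u_0=-\infty$, $u_1=0$, $u_{PQ}=u_P+u_Q$ and $u_{P+Q}\le\max(u_P,u_Q)$.

\begin{fact}\label{trop}
Let $I$ be prime. Then $\Trop(W)$ is the support of a rational fan of pure dimension $\dim W$, and it does not change when $L$ is extended. For $\tau\in\Trop(W)$, the ideal $\ini_\tau I$ has the same height as $I$. Moreover, $\Trop(W)$ is the set of vectors $(u_{t_i})_i$, where $u$ is a seminorm on $L[W]$ that vanishes on $L^*$.
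\end{fact}

We write $dd^c=\frac{i}{\pi}\partial\bar\partial$ and abbreviate plurisubharmonic to psh.

\begin{fact}\label{BT}
Let $T$ be a closed positive current on a complex manifold and let $v_1,\dots,v_j$ be continuous psh functions. Then $dd^cv_1\wedge\dots\wedge dd^cv_j\wedge T$ is a closed positive current. It is symmetric in the $v_i$ and weakly continuous in $T$. If it is a measure, its mass on a relatively compact open set does not change when $v_1$ is modified on a compact subset. If $T$ is smooth, it gives no mass to proper analytic subsets.
\end{fact}

We will apply the same argument to $V$ and to $Z$, so we work in a setting that includes both.

\begin{nota}\label{setting}
Let $Z\subseteq\C^n$ be irreducible and additively free, of dimension $d$. Let $U\subseteq Z\times(\C^*)^m$ be closed, irreducible, of dimension $p$ and dominant over $Z$. Let $k\subseteq\C$ be a countable algebraically closed field over which all the data are defined. Put $L=k(Z)$ and
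$$\cA=k[Z][t^{\pm1}],\qquad t=(w_1,\dots,w_m,E_1,\dots,E_n).$$
We regard $P\in\cA$ as a function of $(z,w)\in U$ by setting $E_j=e^{z_j}$. We write $I(U)$ for the ideal of $U$ in $L[w^{\pm1}]$, which has height $m+d-p$. For $R\geq1$ put
$$\zeta=z/R,\qquad\eta=(\log|w_i|/R)_{i\le m},\qquad y=(\zeta,\eta),\qquad\tau=(\eta,\re\zeta).$$
For $P\in\cA$ put $u_P=\frac1R\log|P|$. For a finite set $\cP$ of nonzero elements of $\cA$ put
$$u_\cP=\max_{P\in\cP}u_P,\qquad h_\cP=\max_{P\in\cP}h_P(\tau),\qquad s_\cP=h_\cP-u_\cP.$$
Both $u_\cP$ and $h_\cP$ are psh, and $s_\cP\geq-o(1)$ where $y$ is bounded. So $s_\cP$ measures the cancellation among the terms.

By a \emph{coordinate} we mean one of the $z_j$ or $\log w_i$. To it we attach the form $dd^c|\zeta_j|^2$ or $dd^c\eta_i^2$. For a set $I$ of coordinates, $\beta_I$ is the product of the attached forms. The sum of all these forms is $\beta=dd^c|y|^2$. All integrals over $U$ are computed on a resolution of singularities, on which $y$ is proper.
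\end{nota}

A family of measures depending on $R$ is \emph{locally bounded} if, for every $A$, its mass on $\{|y|\le A\}$ is bounded independently of $R$.

\begin{lem}\label{CLN}
\begin{enumerate}
\item Let $I$ be a set of $p$ coordinates, $a$ of which are among the $z_j$. The image of $R^{p-d}\beta_I$ under the corresponding components of $y$ is at most $CR^{a-d}$ times Lebesgue measure, and it is zero if $a>d$. In particular $R^{p-d}\beta^p$ is locally bounded.
\item Let $v_1,\dots,v_j$ be continuous and psh with $|v_i|\le M_i$ on $\{|y|\le A+1\}$. Then $R^{p-d}dd^cv_1\wedge\dots\wedge dd^cv_j\wedge\beta^{p-j}$ has mass at most $C_AM_1\cdots M_j$ on $\{|y|\le A\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The form $\beta_I$ vanishes unless the corresponding $z_j$ and $w_i$ are algebraically independent on $U$, in which case they define a map of finite degree. Integrating $dd^c\eta_i^2$ over the argument of $w_i$ gives a constant times $d\eta_i/R$. This proves (1). The real components of $y$ are pluriharmonic, so $\pm dd^c\varphi\le C\beta$ for every smooth compactly supported function $\varphi$ of $y$. Part (2), which is the Chern--Levine--Nirenberg inequality, follows from (1) by integrating by parts $j$ times against such functions.
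\end{proof}

\section{Transversality in the limit}\label{sec:transversal}

In this section we attach a prime ideal to each limit of points of $U$. It records the algebraic relations that hold up to an exponentially small error. We then separate the limits at which these relations are transversal to the graph of the exponential map from the remaining ones.

Fix an ultrafilter on $[1,\infty)$ containing no bounded set. From now on, limits, $o(1)$ and the phrase ``for large $R$'' refer to it. Since it is arbitrary, our final estimates will hold as $R\to\infty$.

For each $R$, the functions $y$ and $u_P$ map $U$ to the locally compact metrizable space $\cY=\C^n\times\R^m\times[-\infty,\infty]^{\cA}$. We use the same name for a subset of $\cY$ and for its preimage in $U$. Let $\cX\subseteq\cY$ be the closed set of all limits of images of points $x_R\in U$. A locally bounded family of measures $\mu_R$ on $U$ has a weak limit $\mu$, which is carried by $\cX$. We have $\lim\mu_R(X)\le\mu(X)$ for compact $X$, and $\lim\mu_R(X)\geq\mu(X)$ for open $X$.

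At a point of $\cX$, the map $P\mapsto u_P$ is a seminorm on $\cA$. It satisfies $u_{t^\chi}=\langle\chi,\tau\rangle$, it is $-\infty$ on the ideal of $U$, and $u_a\le0$ for $a\in k[Z]$.

\begin{defn}
A point of $\cX$ is \emph{generic} if $u_a=0$ for all nonzero $a\in k[Z]$. Then $u$ extends to $L[t^{\pm1}]$. The \emph{type} of the point is the pair $(\Lambda,\fp)$, where
$$\Lambda=\{\chi\in\Z^{m+n}:\langle\chi,\tau\rangle=0\},\qquad\fp=\{P\in L[\Lambda]:u_P<0\},$$
and $L[\Lambda]$ is spanned by the $t^\chi$ with $\chi\in\Lambda$. The \emph{height} of the point is the height of $\fp$. We write $\fP=\fp L[t^{\pm1}]$.
\end{defn}

There are countably many types. The group $\Lambda$ is a direct summand, the ideals $\fp$ and $\fP$ are prime and have the same height, and
\begin{equation}\label{initial}
s_P>0\quad\text{if and only if}\quad\ini_\tau P\in\fP.
\end{equation}
Whenever $\Lambda$ is a direct summand we fix a basis $\chi_1,\dots,\chi_r$ and put $\|\tau\|_\Lambda=\max_i|\langle\chi_i,\tau\rangle|$. An element of $L[\Lambda]$ has \emph{degree at most $D$} if it is a polynomial of degree at most $D$ in $t^{\chi_1},\dots,t^{\chi_r}$.

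\begin{lem}\label{height}
Let $c\le r$ and let $\cP\subseteq k[Z][\Lambda]$ be a finite set generating an ideal of height greater than $c$ in $L[\Lambda]$. There is $C$ such that every generic point with $u_\cP<-C\|\tau\|_\Lambda$ has height greater than $c$.
\end{lem}

\begin{proof}
For each choice of $r-c$ of the $t^{\chi_i}$, the ideal contains a nonzero polynomial $Q$ in these variables alone. Write these finitely many $Q$ in terms of $\cP$. If $C$ is large, the hypothesis gives $s_Q>0$ for all of them, so $\ini_\tau Q\in\fP$. Hence any $r-c$ of the $t^{\chi_i}$ are algebraically dependent modulo $\fP$. So $\fP\cap L[\Lambda]$ has height greater than $c$, and then so does $\fP$.
\end{proof}

Let $I$ be a set of coordinates such that the $z_j\in I$ are algebraically independent on $Z$. For other sets $\beta_I=0$, and we ignore them. Complete these $z_j$ to a transcendence basis $(z_j)_{j\in B}$ of $L$. Extend $\xi=\partial/\partial z_j$ to $L[t^{\pm1}]$ by $\xi w_i=0$ and $\xi E_l=E_l\,\xi z_l$. Let $\cD_I$ consist of the $\partial/\partial z_j$ with $j\in B$ and $z_j\notin I$, together with the $w_i\partial/\partial w_i$ with $\log w_i\notin I$. These $d+m-|I|$ derivations commute, and their $L$-span does not depend on $B$. Each of them multiplies every monomial by an element of $L$.

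\begin{defn}
A prime ideal of $L[\Lambda]$, with local ring $(\cO,\fm)$, is \emph{$I$-transversal} if the elements of $\cD_I$ span the dual of $\fm/\fm^2$. A point of $\cX$ is \emph{$I$-transversal} if it is generic and $\fp$, or equivalently $\fP$, is $I$-transversal. Otherwise it is \emph{$I$-degenerate}.
\end{defn}

\begin{obse}\label{basic}
An $I$-transversal point has height at most $d+m-|I|$, and it is $J$-transversal for every $J\subseteq I$. Also, suppose that some derivations of a regular local ring containing $\mathbb{Q}$ span the dual of $\fm/\fm^2$. Then $P\in\fm^j$ if and only if $\xi^\alpha P\in\fm$ for all words $\xi^\alpha$ of length less than $j$ in these derivations, as one sees from the leading form of $P$.
\end{obse}

\begin{lem}\label{multiplicity}
Let $Q\in L[\Lambda]$ be nonzero of degree at most $D$. Let $\cQ$ be the set of nonzero $\xi^\alpha Q$, for words of length at most $D$ in $\cD_I$, multiplied by a common denominator from $k[Z]$. Then $s_\cQ=0$ at every $I$-transversal point.
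\end{lem}

\begin{proof}
Note that $h_\cQ=h_Q$, and that $\xi^\alpha\ini_\tau Q$ is the part of $\xi^\alpha Q$ of weight $h_Q(\tau)$. If $s_\cQ>0$, all these parts lie in $\fP$ by \eqref{initial}. By Observation \ref{basic}, $\ini_\tau Q$ vanishes to order greater than $D$ at $\fP$. This is impossible for a nonzero polynomial of degree at most $D$ in a system of coordinates of the torus.
\end{proof}

For primes that are not transversal we can do much better than order $D$.

\begin{prop}\label{auxiliary}
Let $\fp\subseteq L[\Lambda]$ be a prime of height $c$ that is not $I$-transversal, with local ring $(\cO,\fm)$. Let $D$ be large and $N=\lceil D^{1+1/(2c)}\rceil$. There are $G_1,\dots,G_e\in\fm$ and a nonzero $Q\in L[\Lambda]$ of degree at most $D$ such that
$$\xi G_a\in\fm^N\qquad\text{and}\qquad\xi^\alpha Q\in(G_1,\dots,G_e)+\fm^N$$
for all $\xi\in\cD_I$ and all words $\xi^\alpha$ of length at most $D$ in $\cD_I$.
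\end{prop}

\begin{proof}
Let $\rho<c$ be the rank of $\cD_I$ on $\fm/\fm^2$ and let $e=c-\rho$.

\textbf{Claim.} There are $G_1,\dots,G_e$ in the maximal ideal of the completion $\hat\cO$, linearly independent in $\fm/\fm^2$, that are killed by $\cD_I$.

Write $\chi=(\chi',\chi'')\in\Z^m\times\Z^n$. The differentials of $\cO$ over $k$ have a basis formed by the $dz_j$ with $j\in B$ and the forms $\omega_\chi=dt^\chi/t^\chi-d\langle\chi'',z\rangle$, with $\chi$ in the basis of $\Lambda$. The $\partial/\partial z_j$ kill $\omega_\chi$, and $w_i\partial/\partial w_i$ sends it to $\chi'_i$. So the annihilator of $\cD_I$ has a basis of closed forms $\theta_1,\dots,\theta_b$ that are independent modulo $\fm$.

Write $\hat\cO=k'[[x_1,\dots,x_c]]$ with $k\subseteq k'$. By the formal Poincar\'e lemma, $\theta_j=\bar\theta_j+dS_j$, where $\bar\theta_j$ is a closed form of $k'$ and $S_j$ is in the maximal ideal. The linear relations among the $\bar\theta_j$ correspond to the elements of $\fm/\fm^2$ killed by $\cD_I$, so they form a space of dimension $e$. Say that $\bar\theta_1,\dots,\bar\theta_{b-e}$ are independent, and let $j$ range over these indices. Complete them to a basis of closed forms of $k'$. The dual derivations $\partial_i$ commute.

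Fix $a>b-e$ and write $\bar\theta_a=\sum_jf_j\bar\theta_j$. Since this form is closed, $\partial_if_j=\partial_jf_i$ for $i\le b-e$, and $\partial_if_j=0$ for the other $i$. Hence there are $f_\alpha\in k'$, for nonzero $\alpha\in\mathbb{N}^{b-e}$, with $f_{1_j}=f_j$ and $df_\alpha=\sum_jf_{\alpha+1_j}\bar\theta_j$, where $1_j$ is the $j$-th unit vector. Put
$$G=S_a-\sum_{\alpha\neq0}f_\alpha\frac{S^\alpha}{\alpha!},\qquad H_j=\sum_{\alpha}f_{\alpha+1_j}\frac{S^\alpha}{\alpha!}.$$
Then
$$dG=dS_a-\sum_j(H_j-f_j)\bar\theta_j-\sum_jH_j\,dS_j=\theta_a-\sum_jH_j\theta_j.$$
So $\cD_I$ kills $G$, and the $e$ series obtained in this way have independent differentials modulo $\fm$. This proves the claim.

Now choose $\xi_1,\dots,\xi_\rho\in\cD_I$ independent on $\fm/\fm^2$. Consider the $Q$ of degree at most $D$ such that $\xi^\alpha Q\in\fp$ for all $\alpha\in\mathbb{N}^\rho$ with $|\alpha|<j$. By the Leibniz rule they form an $L$-vector space, on which the maps $Q\mapsto\xi^\alpha Q\bmod\fp$ with $|\alpha|=j$ are $L$-linear. The derivations preserve the degree, so each of these maps has rank $O(D^{r-c})$. Reaching $j=N+D$ therefore costs
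$$O\big((N+D)^{c-1}D^{r-c}\big)=o(D^r)$$
linear conditions, and a nonzero $Q$ exists for large $D$.

The derivations in $\cD_I$ act on the regular local ring $\hat\cO/(G_1,\dots,G_e)$, and $\xi_1,\dots,\xi_\rho$ span the dual of its cotangent space. By Observation \ref{basic}, $Q$ has order at least $N+D$ in this ring. So its derivatives of length at most $D$ have order at least $N$. Finally, replace each $G_a$ by an element of $\cO$ congruent to it modulo $\fm^{N+1}$.
\end{proof}

We end the section by showing that the volume of $U$ is carried by transversal points. This is the only place where additive freeness is used.

\begin{lem}\label{nocancel}
Let $w_I$ be a tuple of $l$ of the $w_i$ and let $\beta_I$ be the product of their forms. Consider the limit of the measures $\beta^d\times R^{l}\beta_I$ on $Z\times(\C^*)^l$. Almost everywhere, $s_P=0$ for all nonzero $P\in k[Z][w_I^{\pm1},E^{\pm1}]$.
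\end{lem}

\begin{proof}
Write $P=\sum P_\gamma w^\gamma$ with $P_\gamma\in k[Z][E^{\pm1}]$. For fixed $\zeta$ and almost all $\eta$, the numbers $h_{P_\gamma}+\langle\gamma,\eta\rangle$ are distinct. So we may assume that $l=0$, and we argue by induction on the number of terms of $P=\sum a_\chi E^\chi$.

Given $d$ algebraically independent $z_j$, a nonzero $a\in k[Z]$ divides a nonzero polynomial $b$ in these variables. The quotient is polynomially bounded and $\frac1R\log|b|\to0$ in measure. So $u_a=0$ almost everywhere, which settles the case of one term.

Suppose there are at least two terms and fix one of them, $\chi_0$. For $\chi\neq\chi_0$, the form $d\log(a_\chi/a_{\chi_0})+d\langle\chi-\chi_0,z\rangle$ is nonzero. Indeed, on a smooth projective model of $Z$ the first summand has at most simple poles, while the second has a multiple pole because $\langle\chi-\chi_0,z\rangle$ is not constant. Choose a derivation $\xi$ of $k[Z]$ that kills none of these forms, and extend it by $\xi E_j=E_j\,\xi z_j$. Then
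$$P'=a_{\chi_0}\xi P-\big(\xi a_{\chi_0}+a_{\chi_0}\xi\langle\chi_0,z\rangle\big)P$$
has exactly the monomials of $P$ other than $E^{\chi_0}$.

Fix $M>0$ and let $v=\frac1R\log(|P|^2+e^{-2MR})$. This is a psh function, bounded on $\{|y|\le A\}$ uniformly in $R$. By Lemma \ref{CLN} applied to $v$ and to $(v+C)^2$, the measures $(dd^cv+dv\wedge d^cv)\wedge\beta^{d-1}$ are locally bounded. They dominate a constant multiple of
$$\frac{|dP|^2}{|P|^2+e^{-2MR}}\,\beta^d,$$
where $|dP|$ is the Euclidean norm on $Z$. The length of $\xi$ is polynomially bounded, so in the limit $u_{P'}\le\max(u_P,-M)$ almost everywhere. As $M$ is arbitrary, the induction hypothesis gives $u_P\geq h_{P'}$. Using two different choices of $\chi_0$ we get $u_P\geq h_P$.
\end{proof}

\begin{cor}\label{start}
If $|I|=p$, the limit of $R^{p-d}\beta_I$ on $U$ is carried by $I$-transversal points.
\end{cor}

\begin{proof}
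By Lemma \ref{CLN} the limit is zero unless $I$ contains exactly $d$ of the $z_j$. In that case let $w_I$ be the tuple of the $w_i$ with $\log w_i\in I$. The image of the measure is bounded by a multiple of the one in Lemma \ref{nocancel}. So almost every point is generic and satisfies $\fP\cap L[w_I^{\pm1},E^{\pm1}]=0$. The local ring at $\fP$ is then a localization of a polynomial ring in the remaining $w_i$ over a field of characteristic zero. The partial derivatives in these variables span the dual of its cotangent space.
\end{proof}

\section{Degenerate points and energy}\label{sec:energy}

Our goal in this section is to show that if the degenerate points carry no area, then they carry no energy either. This will allow us to impose one more equation without losing transversality.

\begin{nota}
Let $J$ be a set of coordinates and let $T$ be a product of $p-1-|J|$ smooth closed positive $(1,1)$-forms, which may depend on $R$. Put $\Omega=R^{p-d}T\wedge\beta_J$. We call $\Omega\wedge\beta$ the \emph{area} and assume that it is locally bounded. For locally Lipschitz $f,f'$ we write $\langle\nabla f,\nabla f'\rangle$ for the measure $df\wedge d^cf'\wedge\Omega$, and $|\nabla f|^2$ when $f=f'$. The \emph{energy} of $f$ is $\int|\nabla f|^2$. A \emph{small cut-off} is a family of Lipschitz functions $f:U\to[0,1]$ with bounded energy, supported in a fixed set $\{|y|\le A\}$, whose supports have area $o(1)$.
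\end{nota}

If $f$ is a Lipschitz function of $y$, then $|\nabla f|^2$ is at most a constant times the area.

\begin{lem}\label{energy}
Let $s=s_\cP$, let $M$ be a Lipschitz constant for $h_\cP$, and let $K>0$.
\begin{enumerate}
\item $\int_{\{|y|\le A,\ s<K\}}|\nabla s|^2\le C_A(KM+K^2)+o(1)$, where $C_A$ does not depend on $\cP$ or $K$.
\item If $f$ is a small cut-off, then $\int_{\{s<K\}}f^2|\nabla s|^2\le4K^2\int|\nabla f|^2+o(1)$.
\item Let $0<2\delta<K$ and let $\Phi:U\to[0,1]$ be Lipschitz and supported in $\{|y|\le A\}$. Assume that $\supp\Phi\cap\{s\geq\delta\}$ has area $o(1)$ and that $\int_{\{s\geq\delta\}}|\nabla\Phi|^2=o(1)$. Then
$$\int_{\{2\delta<s<K\}}\Phi|\nabla s|^2\le\frac K\delta\int_{\{\delta<s<2\delta\}}\Phi|\nabla s|^2+o(1).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $h=h_\cP$ and $\bar s=\min(s,K)$. The function $h-\bar s=\max(u_\cP,h-K)$ is psh and locally Lipschitz. So for every compactly supported Lipschitz $\phi\geq0$,
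\begin{equation}\label{super}
\int\langle\nabla\bar s,\nabla\phi\rangle\ \geq\ \int\langle\nabla h,\nabla\phi\rangle=-\int\phi\,dd^ch\wedge\Omega.
\end{equation}
The measure $dd^ch\wedge\Omega$ has mass at most $C_AM$ on $\{|y|\le A+1\}$, by integration by parts. We also have $0\le K-\bar s\le K+o(1)$ there.

For (1), take $\phi=\varphi^2(K-\bar s)$, where $\varphi$ is a smooth function of $y$ equal to $1$ on $\{|y|\le A\}$ and supported in $\{|y|\le A+1\}$. We get
$$\int\varphi^2|\nabla\bar s|^2\le2\int\varphi(K-\bar s)\langle\nabla\bar s,\nabla\varphi\rangle+C_A(K+o(1))M,$$
and we conclude by the Cauchy--Schwarz inequality.

If $\phi$ has bounded energy and its support has area $o(1)$, the middle term of \eqref{super} is $o(1)$, again by Cauchy--Schwarz. For (2), apply this to $\phi=f^2(K-\bar s)$ and argue as in (1). For (3), apply it to $\phi=\Phi\,\theta(\bar s)$, where $\theta$ vanishes outside $[\delta,K]$, equals $1$ at $2\delta$ and is affine on $[\delta,2\delta]$ and on $[2\delta,K]$. The term containing $\nabla\Phi$ is $o(1)$, so $\int\Phi\,\theta'(\bar s)|\nabla\bar s|^2\geq-o(1)$. This gives (3).
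\end{proof}

By (1), the measures $|\nabla\min(s_\cP,K)|^2$ are locally bounded. We call their limits the \emph{energy measures}, and we say that a subset of $\cX$ is \emph{polar} if it is null for all of them. A countable union of polar sets is polar. Part (2) gives the following test.

\begin{obse}\label{test}
Suppose there are small cut-offs of arbitrarily small limit energy, each equal to $1$ on an open subset of $\cY$ containing $X$. Then $X$ is polar.
\end{obse}

\begin{prop}\label{key}
If the set of $J$-degenerate points is null for the limit of the area, then it is polar.
\end{prop}

\begin{proof}
Let $\psi$ be $0$ on $[-\infty,1]$, $1$ on $[2,\infty]$ and affine in between. Fix $A$ and $0<\eps<1$. Let $\varphi$ be a smooth function of $y$ with values in $[0,1]$, equal to $1$ on $\{|y|\le A+1\}$ and supported in $\{|y|\le A+2\}$. By hypothesis, a compact subset of $\cY$ that meets $\cX$ only in degenerate points has area $o(1)$.

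We start with the points that are not generic. Let $a\in k[Z]$ be nonzero and $s=s_a$, so that $M=0$. Lemma \ref{energy}(3) with $\Phi=\varphi$ and $K=2\eps$, followed by Lemma \ref{energy}(1), gives
$$\int_{\{\eps<s<2\eps\}}\varphi|\nabla s|^2\le C\eps\delta+o(1)$$
for all small $\delta$. So the small cut-off $\varphi\,\psi(s/\eps)$ has energy $o(1)$, and $\{s>2\eps,\ |y|<A\}$ is polar. It follows that the set of points that are not generic is polar.

We treat the generic degenerate points by descending induction on their height. Fix a degenerate type $(\Lambda,\fp)$ of height $c$. Let $\cP\subseteq k[Z][\Lambda]$ generate $\fp$ and put $s=s_\cP$. We have $s>0$ at the points of this type. So it suffices to show that the set $X$ of points of this type with $s>3\eps$ and $|y|<A$ is polar.

Take $D$ large, and take $N$, $G_a$ and $Q$ from Proposition \ref{auxiliary}. Let $\cQ$ be as in Lemma \ref{multiplicity} and put
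$$q=s_\cQ,\qquad\gamma=-\frac1R\log\max_a|G_a|,\qquad\delta=4\eps/N.$$
By Lemma \ref{multiplicity}, all points of $\cX$ with $q>0$ are degenerate. There is $g\in k[Z][\Lambda]\setminus\fp$ such that, in the ring $k[Z][\Lambda][1/g]$,
$$G_a\in(\cP),\qquad\xi G_a\in(\cP)^N\quad(\xi\in\cD_J),\qquad\cQ\subseteq(G_1,\dots,G_e)+(\cP)^N.$$
On the region
$$O=\{|y|\le A+1,\ \|\tau\|_\Lambda\le\kappa,\ u_g\geq-\kappa\},$$
each fixed element of this ring is at most $e^{(C\kappa+o(1))R}$ in absolute value, and $h_\cP$ and $h_Q$ are $O(\kappa)$. So if $\kappa>0$ is small, depending on $D$, then on $O$ and for large $R$
\begin{equation}\label{three}
\gamma\geq s-\frac\eps2,\qquad\frac1R\log|\xi G_a|\le-Ns+\eps,\qquad q\geq\min(\gamma,Ns)-\frac\eps2.
\end{equation}
Let $\kappa'>0$ be much smaller than $\kappa$ and $\delta$. Let $\varphi_1$ be a smooth function of $y$ with values in $[0,1]$, equal to $1$ on $\{|y|\le A,\ \|\tau\|_\Lambda\le\kappa'/2\}$ and supported in $\{|y|\le A+1,\ \|\tau\|_\Lambda\le\kappa'\}$. Define
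$$\Phi=\varphi_1\cdot\psi(3+2u_g/\kappa)\cdot\psi(\gamma/\eps),$$
which is supported in $O$. By \eqref{three},
\begin{equation}\label{upstream}
q\geq\eps/2\quad\text{on}\quad\supp\Phi\cap\{s\geq\delta\}.
\end{equation}
In particular this set has area $o(1)$.

\textbf{Claim.} $\int_{\{s\geq\delta\}}|\nabla\Phi|^2=o(1)$.

We differentiate each of the three factors. The contribution of $\varphi_1$ is bounded by a multiple of the area of the set in \eqref{upstream}.

The second factor varies only where $-\kappa\le u_g\le-\kappa/2$. So its contribution comes from the compact set
$$\{|y|\le A+1,\ \|\tau\|_\Lambda\le\kappa',\ u_g\le-\kappa/2,\ s\geq\delta,\ q\geq\eps/2\}.$$
The points of $\cX$ in this set are degenerate. By Lemma \ref{height} applied to $\cP\cup\{g\}$, those that are generic have height greater than $c$, provided $\kappa'$ is small. So this set is polar by the induction hypothesis, and it has area $o(1)$. Since $u_g=h_g-s_g$ and $s_g$ is bounded where the factor varies, the contribution is $o(1)$.

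The third factor varies only where $\gamma\le2\eps$. Modulo the differentials of the coordinates in $J$, the form $dG_a$ is a combination of differentials of coordinates whose coefficients are the $\xi G_a$ with $\xi\in\cD_J$. As $\Omega$ is divisible by $\beta_J$, the measure $|\nabla\gamma|^2$ is at most a constant times $\max|\xi G_a|^2/\max|G_a|^2$ times the area. Where $s\geq\delta$ and $\gamma\le2\eps$, this ratio is at most $e^{-2\eps R}$ by \eqref{three}. This proves the claim.

In the rest of the proof $C$ does not depend on $D$. The function $h_Q$ has Lipschitz constant $O(D)$. By Lemma \ref{energy}(1), $f=\varphi\,\psi(4q/\eps)$ is a small cut-off of energy at most $CD/\eps+o(1)$. By \eqref{upstream}, $f=1$ on $\supp\Phi\cap\{s\geq\delta\}$. So Lemma \ref{energy}(2), with $K=2\delta$, gives
$$\int_{\{\delta<s<2\delta\}}\Phi|\nabla s|^2\le C\delta^2D/\eps+o(1).$$
By the claim we can apply Lemma \ref{energy}(3) with $K=2\eps$, and we get
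$$\int_{\{\eps<s<2\eps\}}\Phi|\nabla s|^2\le C\delta D+o(1).$$
Therefore $\Phi\,\psi(s/\eps)$ is a small cut-off of energy at most $CD/(\eps N)+o(1)$. By \eqref{three} it equals $1$ on the open set
$$\{|y|<A,\ \|\tau\|_\Lambda<\kappa'/2,\ u_g>-\kappa/2,\ s>3\eps\},$$
which contains $X$. Since $D/N\to0$ as $D\to\infty$, Observation \ref{test} shows that $X$ is polar.
\end{proof}

\section{Exponential points and averages}\label{sec:average}

In this section we compare the number of solutions of a system with the Monge--Amp\`ere mass of its tropicalization. We keep Notation \ref{setting}.

\begin{defn}\label{nondeg}
A system $F_1,\dots,F_p\in\cA$ is \emph{nondegenerate} if, for all $\tau\in\R^{m+n}$ and $j\le p$, the ideal of $L[t^{\pm1}]$ generated by $\ini_\tau I(U)$ and $\ini_\tau F_1,\dots,\ini_\tau F_j$ has height at least $m+d-p+j$.
\end{defn}

When $m=0$, this says that the first $j$ initial forms always define a set of codimension $j$ in the torus, or the empty set. That is the meaning of the word in Theorem \ref{main}(iii). For given Newton polytopes it holds for general coefficients.

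\begin{theo}\label{count}
Let $F_1,\dots,F_p$ be nondegenerate. Assume that together with $I(U)$ they generate a prime ideal $\fa$ of $L[t^{\pm1}]$, and that $\fa\cap L[w^{\pm1}]=I(U)$. Let $g\in\cA\setminus\fa$ and let $\varphi\geq0$ be a smooth compactly supported function of $y$. Then
$$\sum_{\substack{x\in U\\F(x)=0,\ g(x)\neq0}}\varphi(y(x))\ \geq\ R^p\int_U\varphi\,dd^ch_{F_1}\wedge\dots\wedge dd^ch_{F_p}\ -\ o(R^d).$$
\end{theo}

\begin{proof}
Write $h_i=h_{F_i}$ and let $\supp\varphi\subseteq\{|y|<A\}$. Take $K$ so large that $h_i>-K$ on $\{|y|\le A\}$ for all $i$. We will put further lower bounds on $K$ below. Let $\theta$ be a smooth convex function that is constant on $[-\infty,-K-1]$ and is the identity on $[-K,\infty)$. Put
$$v_i=\theta(u_{F_i}),\qquad T_j=dd^cv_1\wedge\dots\wedge dd^cv_j.$$
The $v_i$ are smooth and psh, and $u_{F_1},\dots,u_{F_j}\le-K$ on the support of $T_j$. By Lemma \ref{CLN}, the measures $R^{p-d}T_j\wedge\beta^{p-j}$ are locally bounded.

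\textbf{Claim 1.} If $|I|=p-j$, the limit of $R^{p-d}T_j\wedge\beta_I$ is carried by $I$-transversal points.

For $j=0$ this is Corollary \ref{start}. Assume it for $j$, let $|J|=p-j-1$ and put $\Omega=R^{p-d}T_j\wedge\beta_J$. The area is a sum of measures $R^{p-d}T_j\wedge\beta_I$ with $J\subseteq I$. By Observation \ref{basic}, its limit is carried by $J$-transversal points. By Proposition \ref{key}, so is every energy measure. With $u=u_{F_{j+1}}$, we have
$$R^{p-d}T_{j+1}\wedge\beta_J=\theta''(u)|\nabla u|^2.$$
Since $u=h_{j+1}-s_{F_{j+1}}$, the limit of this measure is locally dominated by an energy measure and the area. This proves Claim 1.

\textbf{Claim 2.} Let $M_j=R^{p-d}\int\varphi\,T_j\wedge dd^ch_{j+1}\wedge\dots\wedge dd^ch_p$. Then $M_{j+1}-M_j=o(1)$.

Consider the limit of $R^{p-d}T_j\wedge\beta^{p-j}$ on $\{|y|\le A\}$. By Claim 1, almost every point is generic of height at most $m+d-p+j$. By \eqref{initial}, its ideal $\fP$ contains $\ini_\tau I(U)$ and $\ini_\tau F_1,\dots,\ini_\tau F_j$. By nondegeneracy it cannot also contain $\ini_\tau F_{j+1}$. Hence $u_{F_{j+1}}=h_{j+1}$, and so $v_{j+1}=h_{j+1}$, almost everywhere. These functions are bounded, so
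\begin{equation}\label{Lone}
R^{p-d}\int_{\{|y|\le A\}}|v_{j+1}-h_{j+1}|\,T_j\wedge\beta^{p-j}=o(1).
\end{equation}
Replace $h_{j+2},\dots,h_p$ by smooth convex functions of $y$ within $\eps$ of them. By integration by parts and Lemma \ref{CLN}, this changes $M_j$ and $M_{j+1}$ by $O(\eps)$. After the change, $M_{j+1}-M_j$ is the integral of $v_{j+1}-h_{j+1}$ against a measure bounded by $C_\eps R^{p-d}T_j\wedge\beta^{p-j}$, so it is $o(1)$ by \eqref{Lone}. As $\eps$ is arbitrary, Claim 2 follows.

It remains to show that the sum in the statement is at least $R^d(M_p-o(1))$. Let $\nu$ be the limit of $R^{p-d}T_p$ on $\{|y|\le A\}$. By Claim 1 it is carried by $\emptyset$-transversal points. We consider two cases.

\textbf{Case 1.} $\fa$ is not $\emptyset$-transversal. Proposition \ref{auxiliary} gives a set $\cQ\subseteq\fa$ as in Lemma \ref{multiplicity}. Write its elements in terms of $I(U)$ and the $F_i$. If $K$ is large, we get $s_\cQ>0$ at all generic points with $|y|\le A$ and $u_{F_i}\le-K$ for all $i$. These points are degenerate, so $\nu=0$ and $M_p=o(1)$.

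\textbf{Case 2.} $\fa$ is $\emptyset$-transversal. Then it has height $m+d$. It is locally generated by the $F_i$ and by $m+d-p$ equations of $U$, and the Jacobian matrix of these generators with respect to $\cD_\emptyset$ is invertible at $\fa$. Replace $g$ by a suitable multiple that is not in $\fa$. Then $U$ is smooth where $g\neq0$, and there it carries holomorphic vector fields $X_1,\dots,X_p$ with $X_iF_j=\delta_{ij}$, whose coefficients lie in $\cA[1/g]$.

The ideal $(\fa,g)$ has height greater than $m+d$. By Lemma \ref{height} there is $C$, independent of $K$, such that if $K\geq C$ then $u_g>-C$ holds $\nu$-almost everywhere. There is also $C'>0$, independent of $K$, such that the derivatives of $z$, $\log w$ and $g$ along the $X_i$ are at most $e^{C'R}$ on the compact set $\{|y|\le A+1,\ u_g\geq-C-1\}$. Take $K>C+C'+2$.

The form $dd^cv_i$ is the pullback by $F_i$ of a measure of mass $1/R$ on the disc of radius $e^{-KR}$. So there is a probability measure $\lambda$ on the product of these discs such that
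$$R^d(M_p-o(1))=R^p\int_{\{u_g>-C\}}\varphi\,T_p=\int\sum_{\substack{F(x)=a\\u_g(x)>-C}}\varphi(y(x))\,d\lambda(a).$$
Fix $a$. Starting at a point $x$ of the inner sum with $|y(x)|\le A$, follow the vector field $-\sum a_iX_i$ for unit time. By the choice of $K$, the flow stays in the compact set above and changes $y$ by $o(1)$. It ends at a point where $F=0$ and $g\neq0$, and different $x$ give different endpoints. The average number of starting points is $O(R^d)$, so the change in $\varphi$ contributes $o(R^d)$. This finishes the proof.
\end{proof}

Now let $V\subseteq\C^n\times(\C^*)^n$ be irreducible, additively free and of dimension $n$. We take $U=V$ and $m=p=n$, and we put $l_j=\re\zeta_j-\eta_j$.

\begin{theo}\label{density}
Let $V'\subsetneq V$ be Zariski closed and let $\varphi\geq0$ be continuous with compact support in $\C^n$. Then, as $R\to\infty$,
$$\sum_{(z,w)\in(V\setminus V')\cap\Gamma}\varphi(z/R)\ \geq\ \int_{\mathbb{S}^n}\sum_{(z,w)\in V\cap\Gamma_c}\varphi(z/R)\,dc\ -\ o(R^d).$$
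The integral on the right equals $R^n\int_V\varphi(\zeta)\bigwedge_{j\le n}dd^c\max(l_j,0)$.
\end{theo}

\begin{proof}
Let $F_j=E_j/w_j-1$. Then $h_{F_j}=\max(l_j,0)$. Each $\ini_\tau F_j$ is either a unit or $F_j$ itself, and it is the only generator involving $E_j$. So the system is nondegenerate by Fact \ref{trop}, and $\fa$ is the prime ideal of a copy of $W$.

Consider the map $(z,w)\mapsto(e^{z_j}/w_j)_j$ on $V$. Its critical values, and the image of the singular locus, lie in a countable union of proper local analytic subsets, and so they meet $\mathbb{S}^n$ in a null set. Off these loci, $R^n\bigwedge dd^c\max(l_j,0)$ is the pullback of the Haar measure of $\mathbb{S}^n$. By Fact \ref{BT} this gives the second assertion, and both sides vanish if every point is critical.

This measure, and the exponential points, lie over $\eta=\re\zeta$. So we may multiply $\varphi$ by a cut-off in $\eta$, and by Lemma \ref{CLN} we may assume that $\varphi$ is smooth. Now apply Theorem \ref{count} to a polynomial $g$ vanishing on $V'$ but not on $V$.
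\end{proof}

The next example shows that the theorem fails at smaller orders of growth.

\begin{example}\label{resonance}
Let $V\subseteq\C^3\times(\C^*)^3$ be defined by $2\pi iz_2=z_1^2$, $w_1=1$ and $(1-w_2)w_3=1$. It is additively free and $d=2$. For almost every $c$, the number of points of $V\cap\Gamma_c$ with $|z|\le R$ is at least a constant times $R^{3/2}$. But $e^{z_1}=1$ forces $e^{z_2}=1$, so $V\cap\Gamma=\emptyset$.
\end{example}

\section{Density and geometry at infinity}\label{sec:geometry}

In this section we give conditions under which the masses of the previous section have order $R^d$, and we prove the main theorem. We keep $U=V$ and write
$$\Sigma=\Trop(W),\qquad S=\{\zeta\in Z_\infty:\re\zeta\in\Sigma\}.$$
Note that $0\in S$. Let $\mu$ be the limit of $R^{n-d}\beta^n$ on $V$. We say that $V$ has \emph{positive density} if the integral in Theorem \ref{density} is at least a positive constant times $R^d$, for some $\varphi$ and all large $R$.

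\begin{lem}\label{support}
Every generic point of $\cX$ has $y\in Z_\infty\times\Sigma$. Every point of $\supp\mu$ is generic, and every element of $Z_\infty\times\Sigma$ is the value of $y$ at a point of $\supp\mu$.
\end{lem}

\begin{proof}
The first assertion follows from Facts \ref{cone} and \ref{trop}. The second follows from Corollary \ref{start}, since being generic is a closed condition.

The image of $\supp\mu$ under $y$ is closed. So for the third assertion we may take $\zeta_0\in Z_\infty$ and $\eta_0$ in the relative interior of a maximal cone $\sigma$. Choose a tuple $w_I$ of $n-d$ of the $w_i$ such that $\eta\mapsto\eta_I$ is injective on $\sigma$. By Fact \ref{cone}, the measure of Lemma \ref{nocancel} gives positive limit mass to every neighbourhood of $(\zeta_0,\eta_{0,I})$. It suffices to show that, in a small neighbourhood, all points $(z,w_I)$ outside a set of measure $o(1)$ lift to points of $V$ with $\eta$ near $\eta_0$.

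Suppose not. By Lemma \ref{nocancel} there is a family of points without such a lift whose limit satisfies $u_P=h_P$ on $L[w_I^{\pm1}]$, and for which the entries of $\eta_I$ are linearly independent over $\mathbb{Q}$. This family embeds $L(w_I)$ in the ultrapower of $\C$. The ultrapower is an algebraically closed field, valued by the subring of elements of size at most $e^{o(R)}$, and it induces on $L(w_I)$ the monomial valuation with weights $\eta_I$.

Let $\eta$ be the point of $\sigma$ above $\eta_I$. Fact \ref{trop} gives a seminorm on $L[W]$ with weights $\eta$. By linear independence it restricts to the monomial valuation on $L[w_I^{\pm1}]$. Since $\dim W=n-d$, it is a valuation of $k(V)$, which is a finite extension of $L(w_I)$. Every extension of a valuation to a finite extension is induced by an embedding in a given algebraically closed valued overfield. This embedding provides the lifts, a contradiction.
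\end{proof}

The next lemma is an application of the comparison principle of \cite{BT}.

\begin{lem}\label{peak}
Let $B\subseteq\C^n$ be an open ball, let $\rho_0$ be a continuous psh function of $\zeta$, let $g\in k[Z][w^{\pm1}]$, and put $\rho=\rho_0+\max(u_g,-1)$. Assume that
\begin{enumerate}
\item $\rho<0$ at every generic point with $\zeta\in\partial B$ and $\eta=\re\zeta$;
\item $\rho>0$ at some point of $\supp\mu$ with $\zeta\in B$ and $\eta=\re\zeta$.
\end{enumerate}
Then $V$ has positive density.
\end{lem}

\begin{proof}
The set of points of $\cX$ with $\zeta\in\partial B$, $\eta=\re\zeta$ and $\rho\geq0$ is compact and has no generic point. So there is a nonzero $a\in k[Z]$ with $u_a<0$ on it. For $C$ large and $\eps$ small, the psh function
$$\rho_1=\rho+C\max(u_a,-1)+\eps|y|^2$$
is negative at all points of $\cX$ with $\zeta\in\partial B$ and $\eta=\re\zeta$. It is still positive at the point in (2).

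Let $l=\sum_j|l_j|$ and $O=\{\zeta\in B,\ l<1\}$. By compactness there is $\eps'>0$ such that $\eps'\rho_1<l$ on the boundary of $O$ for large $R$. By Fact \ref{BT},
$$\int_O(dd^cl)^n=\int_O\big(dd^c\max(l,\eps'\rho_1)\big)^n\geq(\eps\eps')^n\int_{O\cap\{\eps'\rho_1>l\}}\beta^n.$$
The last domain is open in $\cY$ and meets $\supp\mu$, so $R^{n-d}$ times the last integral has a positive limit. Finally, $(dd^c|l_j|)^2=0$, so $(dd^cl)^n=2^nn!\bigwedge dd^c\max(l_j,0)$.
\end{proof}

\begin{lem}\label{isolated}
Let $\zeta_0\in S$ and let $\pi:\C^n\to\C^b$ be linear with real coefficients. Assume that $\pi(\re\zeta)=0$ for all $\zeta\in S$ near $\zeta_0$, and that $\zeta_0$ is isolated in its fibre under $\pi|_{Z_\infty}$. Then $V$ has positive density.
\end{lem}

\begin{proof}
On $S$ near $\zeta_0$ we have $\re\sum_j\pi_j(\zeta-\zeta_0)^2=-|\pi(\zeta-\zeta_0)|^2$, which is negative except at $\zeta_0$. Let $\rho_0$ be the left-hand side plus a small positive constant, let $g=1$, and let $B$ be a small ball around $\zeta_0$. By Lemma \ref{support}, the hypotheses of Lemma \ref{peak} hold.
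\end{proof}

We are ready for the main result.

\begin{theo}\label{main}
Let $V\subseteq\C^n\times(\C^*)^n$ be irreducible, additively free and of dimension $n$. Assume one of the following.
\begin{enumerate}
\item[(i)] $Z_\infty$ meets the complex span of each cone of $\Trop(W)$ only at the origin.
\item[(ii)] $d=n-1$ and no nontrivial monomial in $w_1,\dots,w_n$ is algebraic over $\C(Z)$ on $V$.
\item[(iii)] The ideal of $W$ is generated by a nondegenerate system of $d$ Laurent polynomials whose Newton polytopes have dimension $n$.
\end{enumerate}
Then $V\cap\Gamma$ is Zariski dense in $V$. Moreover, there is $\kappa>0$ such that for every Zariski closed $V'\subsetneq V$ and all large $R$, the set $(V\setminus V')\cap\Gamma$ has at least $\kappa R^d$ points with $|z|\le R$.
\end{theo}

We start with (i).

\begin{lem}\label{caseone}
If (i) holds, then $V$ has positive density.
\end{lem}

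\begin{proof}
Let $\sigma$ be a cone of maximal dimension among the cones of $\Sigma$ whose relative interior meets $\re S$. Choose $\zeta_0\in S$ with real part in this relative interior. By maximality, $\re\zeta\in\sigma$ for all $\zeta\in S$ near $\zeta_0$. Let $\pi$ be the quotient by the complex span of $\sigma$. An infinite fibre of $\pi|_{Z_\infty}$ would have an asymptotic direction in $Z_\infty\cap\ker\pi$, which is excluded by (i). So Lemma \ref{isolated} applies.
\end{proof}

In case (ii), $Z_\infty$ may contain lines in the directions of the rays of $\Sigma$. We deal with them by using a function on $W$.

\begin{lem}\label{casetwo}
If (ii) holds, then $V$ has positive density.
\end{lem}

\begin{proof}
Here $W$ is a curve over $L$. Call a place of $k(V)$ over $L$ \emph{infinite} if some $w_i$ has a zero or a pole there. The rays of $\Sigma$ are spanned by the vectors $-(\operatorname{ord}w_i)_i$ at the infinite places. They span $\R^n$, since a monomial without zeros or poles is algebraic over $L$. At a generic point of $\cX$ with $\eta\neq0$, the seminorm on $L[W]$ is a negative multiple of the order at an infinite place, and the multiple is comparable to $|\eta|$.

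Suppose that some $\zeta_0\in S$ has nonzero real part, on the ray spanned by $v$, and that $\zeta_0+\C v\not\subseteq Z_\infty$. Then Lemma \ref{isolated} applies to the quotient by $\C v$. So assume there is no such point. Let $S_0=Z_\infty\cap i\R^n$ and, for each ray, let
$$S_v=\{\zeta\in S_0:\zeta+\C v\subseteq Z_\infty\}.$$
These sets are closed. If $\zeta\in S$ has nonzero real part on the ray of $v$, then $i\im\zeta\in S_v$.

If $S_v=S_0$ for all $v$, then the nonempty set $S_0$ is invariant under every $i\R v$. Then $S_0=i\R^n$, which is impossible because $d<n$. So there are $v$ and $\zeta_0\in S_0\setminus S_v$. No point of $S$ near $\zeta_0$ has nonzero real part on the ray of $v$.

Fix an infinite place with direction $v$. By the Riemann--Roch theorem there is a nonzero function with poles only at this place, which vanishes at the other infinite places and to high order above the singular points of $W$. It belongs to $L[W]$. After clearing denominators we represent it by $g\in k[Z][w^{\pm1}]$. There is $c>0$ such that $u_g\le-c|\eta|$ at all generic points with $\eta=\re\zeta$ and $\zeta$ near $\zeta_0$.

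On the other hand, $\eta\neq0$ holds $\mu$-almost everywhere, by Lemma \ref{CLN}(1). So $u_g\geq-C|\eta|$ almost everywhere, and hence on all of $\supp\mu$. By Lemma \ref{support} there is a point of $\supp\mu$ with $y=(\zeta_0,0)$, and $u_g\geq0$ at this point. Put
$$\rho_0=\eps+\re\sum_j(\zeta_j-\zeta_{0j})^2=\eps+|\re\zeta|^2-|\im(\zeta-\zeta_0)|^2.$$
At generic points with $\eta=\re\zeta$ and $\zeta$ close enough to $\zeta_0$, we get $\rho\le\eps-|\zeta-\zeta_0|^2$. So Lemma \ref{peak} applies to a small ball around $\zeta_0$, with $\eps$ smaller than the square of its radius.
\end{proof}

For (iii) we work on $Z$ instead of $V$.

\begin{lem}\label{casethree}
Let $h_1,\dots,h_d$ be the support functions of $n$-dimensional polytopes in $\R^n$, evaluated at $\re\zeta$. Let $T_0$ be the limit cycle of Fact \ref{cone}. Then $dd^ch_1\wedge\dots\wedge dd^ch_d\wedge T_0\neq0$.
\end{lem}

\begin{proof}
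Let $T=dd^ch_1\wedge\dots\wedge dd^ch_j\wedge T_0$ with $j<d$, and assume that $T\neq0$. Its support is invariant under positive dilations, so it contains the origin. Subtracting a linear function from $h=h_{j+1}$, we may assume that $h\geq3\eps\sum_i|\re\zeta_i|$ for some $\eps>0$. Consider the psh function
$$\rho=\eps\Big(1+\log(1+|\zeta|^2)+3\sum_{i\le n}\log\Big|\frac{\sinh\zeta_i}{\zeta_i}\Big|\Big).$$
Since $|\sinh x/x|\le Ce^{|\re x|}/(1+|x|)$, we have $\rho\le h-\eps\log(1+|\zeta|)+C$. So $\max(h,\rho)=h$ outside a compact set. Near the origin, $\max(h,\rho)=\rho$ is strictly psh. By Fact \ref{BT}, on a large ball
$$\int dd^ch\wedge T\wedge\beta^{d-j-1}=\int dd^c\max(h,\rho)\wedge T\wedge\beta^{d-j-1}>0.$$
The lemma follows by induction on $j$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{main}.}
In cases (i) and (ii), Lemmas \ref{caseone} and \ref{casetwo} show that $V$ has positive density. The ball $B$ used there does not depend on the ultrafilter, so the lower bound holds as $R\to\infty$. We conclude by Theorem \ref{density}, after rescaling $R$ by a constant.

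In case (iii), take $U=Z$, $m=0$ and $p=d$. Let $F_1,\dots,F_d$ be the given system, with denominators cleared and written in the variables $E$. Choose $g$ not vanishing identically on $V$ but vanishing on $V'$, and such that the $F_i$ define $V$ where $g\neq0$. By Facts \ref{cone} and \ref{BT}, the integral in Theorem \ref{count} converges to the integral of $\varphi$ against the measure of Lemma \ref{casethree}. This is positive for a suitable $\varphi$ that does not depend on $V'$, and Theorem \ref{count} gives the result.\hfill$\square$\\

The hypotheses of the theorem are algebraic, which has the following consequences. The second one is the behaviour that quasiminimality predicts.

\begin{cor}
\begin{enumerate}
\item Let $V\subseteq\C^n\times(\C^*)^n$ be irreducible of dimension $n$, and assume that $Z$ lies in no affine hyperplane. For all $M$ in a nonempty Zariski open subset of $GL_n(\C)$, the points of the form $(z,\exp(Mz))$ are Zariski dense in $V$.
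\item Let $(V_a)_{a\in\C}$ be an algebraic family defined over a countable field $k$. Assume that $V_a$ satisfies the hypotheses of Theorem \ref{main} for some $a$ transcendental over $k$. Then $V_a\cap\Gamma$ is Zariski dense in $V_a$ for all but countably many $a$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The variety $\{(Mz,w):(z,w)\in V\}$ is additively free. Its generic fibre has the same tropical variety as $W$, and its asymptotic cone is $MZ_\infty$. A general linear image of a cone of dimension $d$ meets finitely many given subspaces of dimension $n-d$ only at the origin. So (i) holds.

(2) The hypotheses are preserved by automorphisms of the field $\C$, and these act transitively over $k$ on the numbers transcendental over $k$.
\end{proof}

\begin{example}\label{borel}
Let $p_1,\dots,p_n\in\C[x_1,\dots,x_d]$ define a generically finite map, and assume that no nonzero integer combination of them is constant. Let $(a_{ij})$ be a $d\times(n+1)$ matrix all of whose square minors are nonzero. Then the solutions of
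$$a_{i0}+a_{i1}e^{p_1(x)}+\dots+a_{in}e^{p_n(x)}=0\qquad(1\le i\le d)$$
are Zariski dense in $\C^d$. Indeed, let $Z$ be the closure of the image of $(p_1,\dots,p_n)$ and let $W$ be the linear variety defined by the matrix. All Newton polytopes are the standard simplex. On a face with $f$ vertices, the first $j$ initial forms have rank $\min(j,f)$, so they define a set of codimension $j$ in the torus, or the empty set. Thus (iii) holds. The image of the polynomial map contains a Zariski open subset of $Z$, so the density passes to $\C^d$.
\end{example}

\begin{example}
Let $Z\subseteq\C^n$ be any irreducible hypersurface other than a translate of a rational hyperplane, and let $a_1,\dots,a_n$ be distinct. By (ii), the solutions of
$$e^{z_1}+a_1=e^{z_2}+a_2=\dots=e^{z_n}+a_n$$
are Zariski dense in $Z$.
\end{example}

We finish with the two problems that separate these results from the conjecture. The first one no longer involves the exact solutions, by Theorem \ref{density}.

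\begin{ques}
Assume that the product of $W$ with some component of $Z_\infty$ is rotund. Does $V$ have positive density?
\end{ques}

When no such product is rotund, different equations can involve exponents with different rates of growth. Example \ref{resonance} shows that additive freeness is then not enough.

\begin{ques}
Assume that $V$ is free and that $\dim\pi(V)>r$ for every quotient map $\pi$ onto $\C^r\times(\C^*)^r$ given by an integer matrix of rank $r$, with $0<r<n$. Is there a version of Theorem \ref{density} in which the exponents are measured on several scales?
\end{ques}

\end{document}
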